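\documentclass[reqno,12pt]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\leg}[2]{\Bigl(\frac{#1}{#2}\Bigr)}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\title[Multiple Dirichlet series and split symmetric spaces]{On the Weyl group multiple Dirichlet series attached to a split symmetric space}
\author{Claude}
\date{Autonomous unpublished manuscript}

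\begin{document}

\begin{abstract}
We prove that the Borel Eisenstein series of a simply connected Chevalley group, averaged over a genus of rational points of the symmetric space, is up to zeta factors a finite sum of products of two quadratic Weyl group multiple Dirichlet series. Chinta and Offen \cite{CO12} found such a formula for $GL_3$. In types $A$, $D$, $E$, and $G_2$ both factors have the type of the group. In the remaining types they do not: we obtain $D_{r+1}\times D_r$ for $Sp_{2r}$, $A_{2r-1}\times A_1^r$ for $Spin_{2r+1}$, and $E_6\times D_4$ for $F_4$. The proof rests on a local identity, which shows that products of Chinta--Gunnells $p$-parts count integral symmetric elements of the group with prescribed principal minors.
\end{abstract}

\subjclass[2020]{Primary 11F68, 11M41; Secondary 11F67, 11E57}
\keywords{Weyl group multiple Dirichlet series, Eisenstein series, orthogonal period, local density}

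\maketitle

\section{Introduction}
\label{sec:intro}

A Weyl group multiple Dirichlet series is built from a root system $\Phi$ of rank $r$ and the $n$th power residue symbols of a global field. It depends on $r$ complex variables and has one functional equation for each element of the Weyl group. For $n=2$, the series of types $A_2$, $A_3$, and $D_4$ generate the first three moments of quadratic $L$-functions \cite{GH,DGH}. The coefficients are multiplicative only up to residue symbols, so in general there is no Euler product. They are nevertheless determined by local generating functions, the $p$-parts.

The $p$-parts have been described by sums over crystals \cite{BBF}, by averages over the Weyl group \cite{CG07,CG10}, and by Whittaker functions on covering groups \cite{CO13,McN,Chen}. Chinta, Friedberg, and Gunnells \cite{CFG} and Friedlander \cite{Fr} compared the first two descriptions and determined how far the local functional equations characterize a $p$-part. Each of these descriptions is either combinatorial or metaplectic. One would also like to know what the coefficients count, and whether the series can be seen on a linear group.

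For $n=2$ and type $A$, an answer is suggested by Jacquet's conjecture \cite{Jac}, which relates orthogonal periods on the general linear group to Whittaker coefficients on its double cover. Chinta and Offen \cite{CO12} confirmed that an orthogonal period of the Eisenstein series on $GL_3$ is a finite sum of products of two series of type $A_2$. The series of type $A_3$ has been linked to integer cubes by Wen \cite{Wen} and to planes in $\Z^4$ by Chinta and Pereira J\'unior \cite{CP}. Sakellaridis \cite{Sak} computes periods of Eisenstein series for a large class of spherical varieties, but his hypotheses exclude roots of type $N$, which are responsible for the failure of the Euler product here. We know of no published formula of the Chinta--Offen kind for an exceptional group, or in general rank.

In this paper we obtain such a formula in every type. Let $G$ be the simply connected Chevalley group with coroot system $\Phi$. We attach to $\Phi$ a second root system $\Phi^\sharp=\Phi_1\times\Phi_2$, as follows.
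\begin{equation}
\label{eqn:table}
\begin{array}{c|c|c|c}
G&\Phi&\Phi_1&\Phi_2\\ \hline
\text{simply laced or }G_2&\Phi&\Phi&\Phi\\
Sp_{2r}&B_r&D_{r+1}&D_r\\
Spin_{2r+1}&C_r&A_{2r-1}&A_1^r\\
F_4&F_4&E_6&D_4
\end{array}
\end{equation}
Theorem \ref{thm:local} expresses the number of integral symmetric elements of $G$ with given principal minors, modulo the unipotent group, in terms of the quadratic $p$-part of $\Phi^\sharp$. It holds over every nonarchimedean local field of odd residue characteristic. Theorem \ref{thm:global} is the resulting identity of Dirichlet series over any global field of characteristic not $2$. Theorems \ref{thm:exact} and \ref{thm:genus} then evaluate the compact periods of the Borel Eisenstein series over $\Q$. The first is a closed formula at level $2$, and the second treats an arbitrary genus. In the other direction, Corollary \ref{cor:span} shows that for simply laced $\Phi$ every product of two quadratic series of type $\Phi$ arises from these counts.

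The last three rows of \eqref{eqn:table} are not predicted by the case of $GL_3$. There $\Phi_1$ is the simply laced system that folds to $\Phi$, and $\Phi_2$ is the system of long roots of $\Phi$. For instance, a weighted sum of values of an Eisenstein series on $F_4$ involves the series of type $E_6$, together with the series of type $D_4$ that governs the cubic moment.

We prove the local identity by showing that both sides satisfy the same functional equations in each variable, and that these equations have only one solution up to scalars. The uniqueness argument is modeled on \cite[Corollary 5.8]{CFG} and \cite[Corollary 5.2]{Fr}. The derivation of functional equations from Levi subgroups of semisimple rank one is a standard method for spherical functions; see \cite{Hir,Sak}. The main new ingredient is $\Phi^\sharp$, together with a sign rule that matches the two sets of equations. Our results concern $n=2$, trivial twisting parameter, and Eisenstein series. We make no claim about higher covers or about cusp forms.

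Section \ref{sec:prelims} fixes notation and recalls the quadratic series. Section \ref{sec:double} constructs $\Phi^\sharp$. The local identity is proved in Section \ref{sec:local}, the global one in Section \ref{sec:global}, and the period formulas in Section \ref{sec:periods}.

\section{Preliminaries}
\label{sec:prelims}

We collect here the objects that appear on the two sides of our identities.

\subsection{Root systems}
Let $\Phi$ be a reduced root system with simple roots $\alpha_1,\dots,\alpha_r$, Weyl group $W$, and root lattice $\Lambda$. Let $\Lambda_+$ be the set of nonnegative integral combinations of simple roots. Put $a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$. For $\beta=\sum k_i\alpha_i$ we write
\[
\hgt\beta=\sum k_i,\qquad \z^\beta=\prod z_i^{k_i},\qquad n_i(\beta)=-\langle\beta,\alpha_i^\vee\rangle .
\]
The simple reflections are $\sigma_i\beta=\beta+n_i(\beta)\alpha_i$, and they act on monomials by $\sigma_i\z^\beta=\z^{\sigma_i\beta}$.

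Suppose that $\beta\in\Lambda_+$ has $k_i=0$, so that $n_i(\beta)\ge0$. The \emph{$(i,\beta)$-slice} of a power series $\sum f_\gamma\z^\gamma$ is the one-variable series $\sum_{k\ge0}f_{\beta+k\alpha_i}y^k$. For $n\in\Z$ let
\[
\cP_n=\{P\in\C[y]: y^nP(1/y)=P(y)\}.
\]
Then $\cP_n=0$ for $n<0$, and $\cP_n\cP_{n'}\subset\cP_{n+n'}$. Also $y^j+y^{j'}\in\cP_{j+j'}$ for $j,j'\geq0$.

\subsection{Quadratic symbols}
\label{sec:symbols}
Let $K$ be a global field of characteristic not $2$. Let $S$ be a nonempty finite set of places, containing the archimedean and dyadic ones, such that $\cO_S$ is a principal ideal domain. Write $\zeta_S$ for the zeta function of $\cO_S$ and put $K_S=\prod_{w\in S}K_w$. The product $(\cdot,\cdot)_S$ of the Hilbert symbols at $S$ is a perfect pairing on $K_S^\times/K_S^{\times2}$. By class field theory, the image of $\cO_S^\times$ is its own annihilator. Fix a complement $V$ to this image. Every character of $V$ then has the form $(a,\cdot)_S$ with $a\in\cO_S^\times$.

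For each nonzero prime ideal of $\cO_S$ choose a generator $p$ whose class lies in $V$, and let $\cM$ be the monoid generated by these $p$. We write $|c|$ for the norm of $c\in\cM$ and $(\frac{\cdot}{p})$ for the Legendre symbol. Functions on $V$ are regarded as functions on $\cM$. For $K=\Q$ we take $V=\prod_{p\in S,\,p<\infty}\Z_p^\times/\Z_p^{\times2}$, and $\cM$ consists of the positive integers prime to $S$.

\subsection{The quadratic $p$-parts and series}
\label{sec:cg}
Let $q$ be the norm of a prime and put $v=q^{-1/2}$. Suppose first that $\Phi$ is irreducible and is either simply laced or of type $G_2$. In the Chinta--Gunnells action \cite[Section 3]{CG10}, take degree $2$, trivial twisting parameter, and $\gamma(1)=v$, and use the variables $z_i=qx_i$. The action becomes
\begin{equation}
\label{eqn:action}
f|\sigma_i=\frac{1-vz_i^{-1}}{1-vz_i}\,\sigma_if^{\mathrm{even}}+z_i^{-1}\,\sigma_if^{\mathrm{odd}},
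\end{equation}
where $f$ is split according to the parity of $n_i$ on its monomials. Define
\begin{gather*}
F_\Phi(\z)=\prod_{\alpha>0}(1-\z^{2\alpha})^{-1}\sum_{w\in W}\sgn(w)\Bigl(\prod_{\alpha>0,\ w\alpha<0}\z^{2\alpha}\Bigr)(1|w)(\z),\\
D_\Phi(\z)=\prod_{\alpha>0}(1-v^2\z^{2\alpha}).
\end{gather*}
The function $F_\Phi$ is invariant under \eqref{eqn:action}, and $D_\Phi F_\Phi$ is a polynomial, the $p$-part \cite[Theorem 3.5]{CG10}. The constant term of $F_\Phi$ is $1$, since the summands with $w\neq1$ have none; see the proof of \cite[Theorem 3.5]{Fr}.

If $\Phi$ is a product of systems of these types, we let $F_\Phi$ be the product of the functions of its components. It is invariant under the automorphisms of the Dynkin diagram. We will use the notation $D_\Phi$ for root systems of any type.

\begin{lem}
\label{lem:slice}
Let $g$ be the $(i,\beta)$-slice of $F_\Phi$, and let $n=n_i(\beta)$. If $n$ is even, then $(1-vy)g\in\cP_n$. If $n$ is odd, then $g\in\cP_{n-1}$.
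\end{lem}

\begin{proof}
Expand $F_\Phi$ as a power series in the $z_j$, $j\ne i$, with coefficients in $\C(z_i)$. Since $D_\Phi F_\Phi$ is a polynomial, so is $(1-v^2y^2)g$. Let $P=(1-vy)g$ if $n$ is even and $P=g$ if $n$ is odd. Invariance under \eqref{eqn:action} says that $P(y)=y^{2\lfloor n/2\rfloor}P(1/y)$. The set of poles of $P$ in $\C^\times$ is therefore stable under $y\mapsto1/y$. It is contained in $\{\pm v^{-1}\}$, so it is empty, and $P$ is a polynomial.
\end{proof}

Color the simple roots black and white so that adjacent roots have different colors. Define a bilinear form $b_0:\Lambda\times\Lambda\to\Z/2$ by $b_0(\alpha_i,\alpha_j)=a_{ij}$ if $\alpha_i$ is black and $b_0(\alpha_i,\alpha_j)=0$ if $\alpha_i$ is white. Write $F_\Phi=\sum f_\lambda(q)\z^\lambda$. For $d\in\cM^r$ put $\lambda_p=\sum_i\ord_p(d_i)\alpha_i$ and
\begin{equation}
\label{eqn:H}
H(d)=\prod_pf_{\lambda_p}(|p|)\,|p|^{\hgt(\lambda_p)/2}\prod_p\prod_{p'\ne p}\leg{p'}{p}^{b_0(\lambda_p,\lambda_{p'})}.
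\end{equation}
This is the usual twisted multiplicative extension of the prime power coefficients. For a function $\Psi$ on $V^r$, the \emph{quadratic Weyl group multiple Dirichlet series} is
\[
Z_\Phi(\s;\Psi)=\sum_{d\in\cM^r}\frac{H(d)\Psi(d)}{|d_1|^{s_1}\cdots|d_r|^{s_r}}.
\]
It converges absolutely when the real parts of the $s_i$ are large. By quadratic reciprocity, a change of coloring only changes $\Psi$. If $\Phi=\Phi_1\times\Phi_2$ and $\Psi$ is a character, then $Z_\Phi$ is the product of a series of type $\Phi_1$ and a series of type $\Phi_2$.

For simply laced $\Phi$ these are the series of \cite{CG07}. For $G_2$ we have applied the same recipe to the $p$-part of \cite{CG10}. The normalizing zeta factors are included, and the functional equations are centered at $s_i=1/2$.

\subsection{Symmetric elements}
\label{sec:sym}
From now on $\Phi$ is irreducible, of any type. Let $G$ be the simply connected Chevalley group over $\Z$ with coroot system $\Phi$, and let $B=TU$ be its standard Borel subgroup. Thus $\Lambda$ is the cocharacter lattice of $T$, and the $\alpha_i^\vee$ are the simple roots of $G$. Every element of $T$ has the form $t(c)=\prod\alpha_i(c_i)$, and the fundamental weights are given by $\varpi_i(t(c))=c_i$. The \emph{principal minors} $\Delta_i$ are the regular functions on $G$ with $\Delta_i(u^-tu)=\varpi_i(t)$ on the big cell $U^-TU$. The big cell is the open subscheme on which they are all invertible.

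Let $\iota_i:SL_2\to G$ be the embedding attached to the $i$th simple root. Let $g\mapsto{}^tg$ be the antiautomorphism of $G$ that is the identity on $T$ and is matrix transposition on each $\iota_i(SL_2)$. We regard an $r$-tuple $m$ of invertible scalars as the element of the adjoint torus with $\alpha_i^\vee(m)=m_i$, and we put
\[
g^*=m^{-1}({}^tg)m,\qquad X=\{x\in G:x^*=x\},\qquad x\cdot g=g^*xg .
\]
This defines a right action of $G$ on $X$. For $G=SL_{r+1}$ and all $m_i=1$, it is the action on quadratic forms of determinant $1$.

By uniqueness of the decomposition in the big cell, for invertible $c_i$ the map $u\mapsto t(c)\cdot u$ is an isomorphism from $U$ onto the closed subscheme of $X$ defined by $\Delta_i=c_i$, $1\le i\le r$. In particular, over a local field the set of $u$ for which $t(c)\cdot u$ lies in a given compact set is compact.

\section{The doubled root system}
\label{sec:double}

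We define $\Phi^\sharp$ by its Dynkin diagram. At the same time we define a linear map $\lambda\mapsto\bar\lambda$ from its root lattice $\Lambda^\sharp$ to $\Lambda$.

For each $i$ take two vertices $\nu_i$ and $\nu_i'$, both mapping to $\alpha_i$. If $\alpha_i$ and $\alpha_j$ are joined by a simple or a triple bond, place a copy of that bond between $\nu_i$ and $\nu_j'$, and another between $\nu_i'$ and $\nu_j$. When $\Phi$ has no double bond this completes the definition.

Suppose that $\Phi$ has a double bond. Number its diagram along the chain so that $\alpha_1,\dots,\alpha_h$ are long and $\alpha_{h+1},\dots,\alpha_r$ are short. Thus $h=r-1$, $1$, $2$ in types $B_r$, $C_r$, $F_4$, respectively. Join $\nu_h'$ by simple bonds to both $\nu_{h+1}$ and $\nu_{h+1}'$. Put $\mu_h=\nu_h$, and add further vertices $\mu_{h+1},\dots,\mu_r$ with
\[
\bar\mu_k=\alpha_h+2\alpha_{h+1}+\dots+2\alpha_k .
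\]
If $h>1$, join each new vertex to $\nu_{h-1}'$ by a simple bond. All the $\mu_k$ then have the same neighbors.

The resulting diagrams are those of \eqref{eqn:table}, with $D_2=A_1^2$ and $D_3=A_3$. For $F_4$, for example, they are
\[
\begin{array}{ccccccccc}
\nu_4'&-&\nu_3&-&\nu_2'&-&\nu_3'&-&\nu_4\\
&&&&|\\
&&&&\nu_1
\end{array}
\qquad\qquad
\begin{array}{ccccc}
\mu_2&-&\nu_1'&-&\mu_3\\
&&|\\
&&\mu_4
\end{array}
\]

If $\Phi$ has a double bond and $i>h$, let $\tau_i$ be the diagram automorphism of $\Phi^\sharp$ that exchanges $\mu_{i-1}$ and $\mu_i$. In all other cases let $\tau_i$ be the identity. Then $\tau_i$ fixes $\nu_i$ and every $\nu_j'$, and $\overline{\tau_i\lambda}\equiv\bar\lambda\pmod{2\Lambda}$ for all $\lambda$. Finally, define a bilinear form $b:\Lambda^\sharp\times\Lambda^\sharp\to\Z/2$ by
\[
b(\nu_i',\lambda)=\langle\bar\lambda,\alpha_i^\vee\rangle,\qquad b(\nu,\lambda)=0\quad\text{for every other vertex }\nu .
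\]

\begin{lem}
\label{lem:double}
For every $\lambda\in\Lambda^\sharp$, every $i$, and every vertex $\nu$ we have
\begin{gather}
\label{eqn:intertwine}
\sigma_i\bar\lambda=\overline{\sigma_{\nu_i}\sigma_{\nu_i'}\tau_i\lambda},\\
\label{eqn:polar}
b(\nu,\lambda)+b(\lambda,\nu)\equiv\langle\lambda,\nu^\vee\rangle\pmod 2 .
\end{gather}
\end{lem}

\begin{proof}
We may assume that $\lambda$ is a vertex. Suppose that $\lambda=\mu_k$ and $i>h$. The integer $\langle\bar\mu_k,\alpha_i^\vee\rangle$ is $2$ for $k=i$, is $-2$ for $k=i-1$, and is $0$ otherwise. Hence $\sigma_i$ permutes the $\bar\mu_k$ as $\tau_i$ permutes the $\mu_k$. Since no $\mu_k$ is adjacent to $\nu_i$ or $\nu_i'$, this gives \eqref{eqn:intertwine}.

In all other cases $\tau_i\lambda=\lambda$. As $\nu_i$ and $\nu_i'$ are orthogonal, \eqref{eqn:intertwine} then says that
\[
\langle\bar\lambda,\alpha_i^\vee\rangle=\langle\lambda,\nu_i^\vee\rangle+\langle\lambda,\nu_i'^\vee\rangle .
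\]
For $\lambda=\nu_j$ or $\nu_j'$, this is clear unless $\{i,j\}$ is the double bond. There it reads $-2=-1-1$ for $i=h+1$ and $\lambda=\nu_h'$, and it reads $-1=0-1$ for $i=h$. For $\lambda=\mu_k$ with $k>h\geq i$, both sides are $-1$ if $i=h-1$ and $0$ otherwise.

In \eqref{eqn:polar}, replacing any $\mu_k$ by $\nu_h$ changes neither side modulo $2$. So let $\nu\in\{\nu_i,\nu_i'\}$ and $\lambda\in\{\nu_j,\nu_j'\}$. Put $e=1$ if $\nu$ is primed and $e=0$ if not, and define $e'$ in the same way for $\lambda$. The left side is $ea_{ij}+e'a_{ji}$. It is even if $i=j$ or $a_{ij}=0$. It is congruent to $e+e'$ across a simple or triple bond, and to $e'$ across a double bond with $\alpha_j$ long. In each case it is odd exactly when $\nu$ and $\lambda$ are adjacent. All bonds of $\Phi^\sharp$ are simple or triple, so the same is true of the right side.
\end{proof}

The constructions of Section \ref{sec:cg} apply to $\Phi^\sharp$. Fix a coloring in which all the $\mu_k$ have the same color, and let $b_0$ be the associated form on $\Lambda^\sharp$. It also satisfies \eqref{eqn:polar}. Therefore
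\[
\kappa=b+b_0
\]
is symmetric, and $\kappa(\nu,\nu)=0$ for each vertex. For $\lambda=\sum k_\nu\nu$ put
\[
Q(\lambda)=\sum_{\{\nu,\mu\}}\kappa(\nu,\mu)k_\nu k_\mu\in\Z/2,
\]
where the sum is over unordered pairs of distinct vertices. Then $Q(\lambda+\lambda')=Q(\lambda)+Q(\lambda')+\kappa(\lambda,\lambda')$. Each $\tau_i$ preserves $b$, $b_0$, and $Q$.

When $\Phi$ has no double bond we may color the primed vertices black. Then $\kappa(\nu,\mu)=1$ exactly for the pairs $\{\nu_i',\nu_j'\}$ with $\alpha_i$ adjacent to $\alpha_j$.

\section{Local densities}
\label{sec:local}

The aim of this section is to count integral symmetric elements over a local field. Let $K_p$ be a nonarchimedean local field with ring of integers $\cO_p$, uniformizer $p$, and residue field of odd order $q$. Let $\chi$ be the quadratic character of $\cO_p^\times$, and put $\epsilon=\chi(-1)$ and $v=q^{-1/2}$. We assume that the $m_i$ are units.

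\subsection{The local identity}
Let $\phi$ be a $G(\cO_p)$-invariant function on $X(K_p)$ that vanishes outside $X(\cO_p)$. For $t\in T(K_p)$ define the finite sum
\[
r_\phi(t)=\sum_{u\in U(K_p)/U(\cO_p)}\phi(t\cdot u).
\]
It does not change when $t$ is multiplied by the square of an element of $T(\cO_p)$. Write $t=p^\beta\eta$, where $p^\beta=\beta(p)$ and $\eta=t(\eta_1,\dots,\eta_r)\in T(\cO_p)$. Then $r_\phi(t)=0$ unless $\beta\in\Lambda_+$. We form the generating function
\[
R_\phi(\z;\eta)=\sum_{\beta\in\Lambda_+}r_\phi(p^\beta\eta)\,v^{\hgt\beta}\z^\beta .
\]

On the other side, write $F_{\Phi^\sharp}=\sum f_\lambda\z^\lambda$. For $\lambda=\sum k_\nu\nu$ put
\[
\omega_i=\chi\bigl(-m_i\alpha_i^\vee(\eta)\bigr),\qquad \sgn_\eta(\lambda)=\epsilon^{Q(\lambda)}\prod_{i=1}^r\omega_i^{k_{\nu_i'}},
\]
and define a power series in $r$ variables by
\[
F^\natural(\z;\eta)=\sum_{\lambda\in\Lambda_+^\sharp}\sgn_\eta(\lambda)f_\lambda\,\z^{\bar\lambda}.
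\]
If $-1$ is a square in $K_p$, then $F^\natural$ is the product $F_{\Phi_1}F_{\Phi_2}$ evaluated at $z_{\nu_i'}=\omega_iz_i$, and at $z_\nu=\z^{\bar\nu}$ for the other vertices.

\begin{thm}
\label{thm:local}
We have $R_\phi(\z;\eta)=\phi(1)\,D_\Phi(\z)\,F^\natural(\z;\eta)$.
\end{thm}

Two examples illustrate the theorem. In both, all $m_i=1$ and $\phi$ is the characteristic function of $X(\cO_p)$. For $G=SL_3$ and $\beta=\alpha_1+\alpha_2$ it gives
\[
r_\phi(p^\beta\eta)=1+\epsilon\omega_1\omega_2=1+\chi(-\eta_1\eta_2).
\]
This is the number of solutions of $x_{13}^2\equiv-\eta_1/\eta_2\pmod p$, and the factor $\epsilon$ comes from $Q$.

For $G=Sp_4$, with $\alpha_1$ long and $\beta=\alpha_1+2\alpha_2$, it gives
\[
r_\phi(p^\beta\eta)=q+1+\omega_2-\omega_1=q+1+\epsilon-\chi(-\eta_2).
\]
Directly, one must count the operators with square $-1$ that are self-adjoint for a binary form of determinant $\eta_2$ over the residue field. There are $1+\epsilon$ scalar ones and $q-\chi(-\eta_2)$ of trace zero. The leading term $q$ is the contribution of the added vertex $\mu_2$.

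\subsection{Functional equations and uniqueness}
Let $n\geq0$ and $\omega=\pm1$. Call a pair $(g^+,g^-)$ of power series in $y$ \emph{$(n,\omega)$-admissible} if
\begin{equation}
\label{eqn:adm}
\begin{array}{rcll}
(1-vy)(1-\omega vy)\,g^+\in\cP_n&\text{and}&g^-\in\cP_{n-2}&\text{for $n$ even},\\[3pt]
(1-vy)\,g^+\in\cP_{n-1}&\text{and}&(1-\epsilon\omega vy)\,g^-\in\cP_{n-1}&\text{for $n$ odd}.
\end{array}
\end{equation}
These pairs form a vector space. Multiplication by an element of $\cP_{2j}$ carries them to $(n+2j,\omega)$-admissible pairs.

Now let $f(\z;\eta)$ be a power series whose coefficients are functions of the signs $\chi(\eta_1),\dots,\chi(\eta_r)$. Its $(i,\beta)$-slice is uniquely of the form $g^++\chi(\eta_i)g^-$ with $g^\pm$ independent of $\eta_i$. The sign $\omega_i$ is also independent of $\eta_i$. We say that $f$ is \emph{admissible at $i$} if $(g^+,g^-)$ is $(n_i(\beta),\omega_i)$-admissible for all $\beta$ and $\eta$. We say that $f$ is \emph{admissible} if this holds for every $i$.

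\begin{lem}
\label{lem:unique}
An admissible series whose constant term vanishes at $\eta=1$ is zero.
\end{lem}

\begin{proof}
For the $(i,0)$-slice we have $n=0$, and so $g^-=0$. The constant term is thus independent of every $\eta_i$, and it vanishes identically.

If $f\ne0$, choose $\gamma=\sum k_i\alpha_i$ of least height such that the coefficient of $\z^\gamma$ is not identically zero. Fix $i$ and put $\beta=\gamma-k_i\alpha_i$. For some $\eta$, one of the series $g^\pm$ of the $(i,\beta)$-slice vanishes to order exactly $k_i$ at $y=0$. By \eqref{eqn:adm}, so does an element of $\cP_{n'}$ for some $n'\le n_i(\beta)$. That polynomial has degree $n'-k_i$, whence $2k_i\le n_i(\beta)$. This says that $\langle\gamma,\alpha_i^\vee\rangle\le0$. Since this holds for all $i$ and $\gamma\in\Lambda_+$, the squared length of $\gamma$ is at most $0$. Hence $\gamma=0$, a contradiction.
\end{proof}

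\subsection{Functional equations for the densities}
We begin with binary forms. The first of the two counts in the next proof is classical; compare \cite{Zag}.

\begin{lem}
\label{lem:binary}
Let $\delta=p^nw$ with $n\geq0$ and $w\in\cO_p^\times$, and put $\omega=\chi(-w)$. Let $\theta$ be an $SL_2(\cO_p)$-invariant function on the symmetric $2\times2$ matrices of determinant $\delta$, vanishing on those that are not integral. For $a\in\cO_p^\times$ put
\[
L_\theta=\sum_{k\ge0}(vy)^k\sum_{x\in\cO_p/p^k}\theta\begin{pmatrix}p^ka&x\\x&(x^2+\delta)/(p^ka)\end{pmatrix}.
\]
Then $L_\theta/(1-v^2y^2)=g^++\chi(a)g^-$, where $(g^+,g^-)$ is independent of $a$ and is $(n,\omega)$-admissible.
\end{lem}

\begin{proof}
A primitive integral form $A$ represents a unit $a'$, and for any such $a'$ it is equivalent to $\operatorname{diag}(a',\det A/a')$. If $\det A$ is a unit, then $A$ represents every unit and there is one orbit. Otherwise there are two orbits, distinguished by $\chi(A):=\chi(a')$.

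Let $\theta_0$ be the characteristic function of the integral forms. Let $\theta_1(A)=\chi(A)$ for primitive integral $A$, and $\theta_1(A)=0$ otherwise. Then $\theta$ is a linear combination of the functions $\theta_0(p^{-j}A)$ with $0\le 2j\le n$ and $\theta_1(p^{-j}A)$ with $0\le 2j<n$. The series of $\theta_e(p^{-j}A)$ is $(vy)^j$ times the series of $\theta_e$ for the determinant $p^{-2j}\delta$. Since $y^j\in\cP_{2j}$, we may assume that $j=0$.

For even $l\geq0$ put $E_l=1+y^2+\dots+y^l\in\cP_l$, and put $E_{-2}=0$.

For $\theta_0$, the inner sum counts the solutions of $x^2\equiv-\delta\pmod{p^k}$. There are $q^{\lfloor k/2\rfloor}$ of them if $k\le n$. If $k>n$, there are $(1+\omega)q^{n/2}$ for $n$ even and none for $n$ odd. Summing over $k$ gives
\[
\frac{L_{\theta_0}}{1-v^2y^2}=
\begin{cases}
\dfrac{E_n-\omega vyE_{n-2}}{(1-vy)(1-\omega vy)}&\text{for $n$ even},\\[10pt]
\dfrac{E_{n-1}}{1-vy}&\text{for $n$ odd}.
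\end{cases}
\]
This is an admissible $g^+$, with $g^-=0$.

For $\theta_1$ we have $n\ge1$, and the term $k=0$ is $\chi(a)$. For $k\geq1$, the form is integral and primitive exactly when $\ord(x^2+\delta)=k$. The inner sum is then $\chi(a)$ times the sum of $\chi((x^2+\delta)/p^k)$ over these $x$. We evaluate this last sum.
\begin{itemize}
\item If $0<k<n$, we need $2\ord x=k$, and each term is $1$. The sum is $q^{k/2}(1-q^{-1})$ for even $k$ and $0$ for odd $k$.
\item If $k=n$ is odd, we need $2\ord x>n$, and the sum is $q^{(n-1)/2}\chi(w)$.
\item If $k=n$ is even, write $x=p^{n/2}x_0$. The sum of $\chi(x_0^2+w)$ over the residue field is $-1$, so our sum is $-q^{n/2-1}$.
\item If $k>n$, there are no terms unless $n$ is even and $\omega=1$. In that case $x=p^{n/2}(\pm\sqrt{-w}+p^{k-n}x_1)$ with $x_1$ a unit modulo $p^{n/2}$. The term is $\chi(\pm2\sqrt{-w}\,x_1)$, and the sum is $0$.
\end{itemize}
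Since $\chi(w)=\epsilon\omega$, we obtain
\[
\frac{L_{\theta_1}}{1-v^2y^2}=\chi(a)\cdot
\begin{cases}
E_{n-2}&\text{for $n$ even},\\[3pt]
\dfrac{E_{n-1}-\epsilon\omega vyE_{n-3}}{1-\epsilon\omega vy}&\text{for $n$ odd}.
\end{cases}
\]
The factor after $\chi(a)$ is an admissible $g^-$, with $g^+=0$.
\end{proof}

\begin{prop}
\label{prop:R}
The series $R_\phi/D_\Phi$ is admissible.
\end{prop}

\begin{proof}
Fix $i$, an element $\beta=\sum_{j\ne i}k_j\alpha_j$ of $\Lambda_+$, and units $\eta_j$ for $j\neq i$. Put $c_j=p^{k_j}\eta_j$ and
\[
\delta=m_i^{-1}\prod_{j\ne i}c_j^{-a_{ij}}=p^nw .
\]
Then $n=n_i(\beta)$ and $\chi(-w)=\omega_i$.

Let $M$ be the Levi subgroup generated by $T$ and $\iota_i(SL_2)$, and let $N\subset U$ be the unipotent radical of the corresponding parabolic subgroup. Let $\rho:M\to GL_2$ be the representation with highest weight $\varpi_i$, normalized so that $\rho\circ\iota_i$ is the identity. It commutes with transposition. The characters $\varpi_j$, $j\ne i$, extend to $M$, and their common kernel is $\iota_i(SL_2)$. Moreover $\det\rho=\prod_{j\ne i}\varpi_j^{-a_{ij}}$.

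For $x\in M$ put $A(x)=\operatorname{diag}(1,m_i^{-1})\rho(x)$. Then
\[
A(x^*)={}^tA(x),\qquad A(x\cdot\iota_i(g))={}^tg\,A(x)\,g,\qquad \Delta_i(x\cdot u)=A(x)_{11}\quad(u\in N).
\]
It follows that $A$ is an $SL_2(K_p)$-equivariant bijection from
\[
\{x\in M(K_p)\cap X(K_p):\varpi_j(x)=c_j\text{ for all }j\ne i\}
\]
onto the symmetric matrices of determinant $\delta$. Define a function on these matrices by
\[
\theta(A(x))=\sum_{u\in N(K_p)/N(\cO_p)}\phi(x\cdot u).
\]

The group $\iota_i(SL_2(\cO_p))$ normalizes $N(K_p)$ and $N(\cO_p)$ and preserves $\phi$. Hence $\theta$ is $SL_2(\cO_p)$-invariant. The sum is finite by Section \ref{sec:sym}, because every orbit contains a matrix with $A_{11}\ne0$. If $\theta(A)\ne0$, then $A_{11}$ is a value of $\Delta_i$ on $G(\cO_p)$ and so is integral. The same applies to every matrix in the orbit of $A$, and since $2$ is a unit, $A$ is integral.

The group $U$ is the semidirect product of $N$ and the $i$th simple root subgroup, and $A(t(c))=\operatorname{diag}(c_i,\delta/c_i)$. Summing over $N$ first therefore gives
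\[
r_\phi(t(c))=\sum_{x\in K_p/\cO_p}\theta\begin{pmatrix}c_i&c_ix\\c_ix&c_ix^2+\delta/c_i\end{pmatrix}.
\]
Thus the $(i,\beta)$-slice of $R_\phi$ is $L_\theta$ with $a=\eta_i$. By Lemma \ref{lem:binary}, $R_\phi/(1-v^2z_i^2)$ is admissible at $i$.

It remains to multiply by $\prod_{\alpha>0,\ \alpha\ne\alpha_i}(1-v^2\z^{2\alpha})^{-1}$. The $(i,\gamma)$-slices of this product are polynomials, and they vanish unless $\gamma\in2\Lambda$. They lie in $\cP_{n_i(\gamma)}$, because $\sigma_i$ permutes the factors. Since $n_i(\gamma)$ is even, this multiplication preserves admissibility at $i$.
\end{proof}

\subsection{Functional equations for the $p$-parts}
We now show that the other side of Theorem \ref{thm:local} satisfies the same equations. The four conditions in \eqref{eqn:adm} will correspond to the four possible pairs of parities at $\nu_i$ and $\nu_i'$.

\begin{prop}
\label{prop:F}
The series $F^\natural$ is admissible.
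\end{prop}

\begin{proof}
Fix $i$ and $\beta$, and write $n=n_i(\beta)$ and $\tau=\tau_i$. Let $\mathcal L$ be the set of $\lambda\in\Lambda_+^\sharp$ that involve neither $\nu_i$ nor $\nu_i'$ and satisfy
\[
\bar\lambda=\beta+j(\lambda)\alpha_i\quad\text{for some }j(\lambda)\ge0 .
\]
This set is stable under $\tau$. It is finite, because no vertex other than $\nu_i$ and $\nu_i'$ maps to a multiple of $\alpha_i$. For $\lambda\in\mathcal L$ put $l_0=-\langle\lambda,\nu_i^\vee\rangle$, $l_1=-\langle\lambda,\nu_i'^\vee\rangle$, and
\[
g_\lambda(y_0,y_1)=\sum_{k_0,k_1\ge0}f_{\lambda+k_0\nu_i+k_1\nu_i'}\,y_0^{k_0}y_1^{k_1}.
\]
None of these changes when $\lambda$ is replaced by $\tau\lambda$. Comparing coefficients of $\alpha_i$ in \eqref{eqn:intertwine}, we find that
\begin{equation}
\label{eqn:degree}
j(\lambda)+j(\tau\lambda)+l_0+l_1=n .
\end{equation}
Since $j(\lambda)\equiv j(\tau\lambda)\pmod 2$, it follows that $l_0+l_1\equiv n\pmod 2$.

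The vertices $\nu_i$ and $\nu_i'$ are orthogonal, so Lemma \ref{lem:slice} applies to $g_\lambda$ in each variable separately. It shows that
\[
P_\lambda(y_0,y_1)=g_\lambda(y_0,y_1)\prod_{e:\ l_e\text{ even}}(1-vy_e)
\]
is a polynomial that lies in $\cP_{2\lfloor l_e/2\rfloor}$ as a function of $y_e$, for $e=0,1$.

Next we compute the signs. As $\kappa(\nu_i,\nu_i')=0$, we have
\[
\sgn_\eta(\lambda+k_0\nu_i+k_1\nu_i')=\sgn_\eta(\lambda)\,\xi_0^{k_0}\xi_1^{k_1},\qquad \xi_0=\epsilon^{\kappa(\nu_i,\lambda)},\quad\xi_1=\epsilon^{\kappa(\nu_i',\lambda)}\omega_i .
\]
Modulo $2$ we have $b(\nu_i,\lambda)=0$ and $b(\nu_i',\lambda)=n$. Depending on the colors, $b_0(\nu_i,\lambda)$ is $0$ or $l_0$, and $b_0(\nu_i',\lambda)$ is $0$ or $l_1$. Hence
\begin{equation}
\label{eqn:signs}
\xi_0=1\ \text{ if $l_0$ is even},\qquad \xi_1=\epsilon^n\omega_i\ \text{ if $l_1$ is even}.
\end{equation}
The signs $\xi_e$ do not depend on $\eta_i$. The sign $\sgn_\eta(\lambda)$ depends on $\eta_i$ through the factor $\chi(\eta_i)^{b(\lambda,\nu_i)}$, and $b(\lambda,\nu_i)\equiv l_0$ by \eqref{eqn:polar}. Thus $\lambda$ contributes to $g^+$ when $l_0$ is even and to $g^-$ when $l_0$ is odd.

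The function $\sgn_\eta$ is $\tau$-invariant. Averaging over $\tau$, we may therefore write the $(i,\beta)$-slice of $F^\natural$ as
\[
\sum_{\lambda\in\mathcal L}\sgn_\eta(\lambda)\,\frac{\bigl(y^{j(\lambda)}+y^{j(\tau\lambda)}\bigr)\,P_\lambda(\xi_0y,\xi_1y)}{2\prod_{e:\ l_e\text{ even}}(1-\xi_evy)} .
\]
The integers $2\lfloor l_e/2\rfloor$ are even, so the signs $\xi_e$ do not disturb the symmetry of $P_\lambda$. By \eqref{eqn:degree} and \eqref{eqn:signs}, the summands are as follows.
\[
\begin{array}{c|c|c|c|c|c}
l_0&l_1&n&\text{contributes to}&\text{numerator in}&\text{denominator, up to }2\\ \hline
\text{even}&\text{even}&\text{even}&g^+&\cP_n&(1-vy)(1-\omega_ivy)\\
\text{odd}&\text{odd}&\text{even}&g^-&\cP_{n-2}&1\\
\text{even}&\text{odd}&\text{odd}&g^+&\cP_{n-1}&1-vy\\
\text{odd}&\text{even}&\text{odd}&g^-&\cP_{n-1}&1-\epsilon\omega_ivy
\end{array}
\]
These are exactly the conditions \eqref{eqn:adm}.
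\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
An element of $G(\cO_p)$ whose principal minors are units lies in $U^-(\cO_p)T(\cO_p)U(\cO_p)$. Hence the constant term of $R_\phi(\z;\eta)$ is $\phi(\eta)$. The constant term of $F^\natural$ is $1$. By Propositions \ref{prop:R} and \ref{prop:F}, Lemma \ref{lem:unique} applies to $R_\phi/D_\Phi-\phi(1)F^\natural$, and this series is zero.
\end{proof}

\begin{rem*}
Let $x\in X(\cO_p)$ have nonzero principal minors, and let $\phi$ be the characteristic function of its $G(\cO_p)$-orbit. Then $R_\phi\ne0$, so the theorem forces $\phi(1)=1$. Thus this single orbit has the same densities as the whole of $X(\cO_p)$.
\end{rem*}

\section{Global counts}
\label{sec:global}

In this section we multiply the local identities together and find that the signs combine to give the twisted multiplicativity of $Z_{\Phi^\sharp}$. We return to the setting of Section \ref{sec:symbols} and take $m\in(\cO_S^\times)^r$.

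For $c\in\cM^r$, let $r_m(c)$ be the number of $U(\cO_S)$-orbits on
\[
\{x\in X(\cO_S):\Delta_i(x)=c_i\text{ for }1\le i\le r\}.
\]
For $\beta=\sum k_i\alpha_i$ define $s_\beta$ by
\[
s_\beta-\tfrac12=\sum k_i\bigl(s_i-\tfrac12\bigr),
\]
and let $\s^\sharp=(s_{\bar\nu})_\nu$, indexed by the vertices of $\Phi^\sharp$. For a tuple $d=(d_\nu)$ of elements of $\cM$, define $\bar d\in\cM^r$ by $t(\bar d)=\prod_\nu\bar\nu(d_\nu)$, and put
\begin{equation}
\label{eqn:Psi}
\Psi_m(d)=\prod_{i=1}^r(-m_i,d_{\nu_i'})_S\prod_{\{\nu,\mu\}}(d_\nu,d_\mu)_S^{\kappa(\nu,\mu)}.
\end{equation}

\begin{thm}
\label{thm:global}
Let $\psi$ be a function on $V^r$, and put $\Psi(d)=\psi(\bar d)\Psi_m(d)$. Then
\[
\sum_{c\in\cM^r}\frac{r_m(c)\psi(c)}{|c_1|^{s_1}\cdots|c_r|^{s_r}}=\frac{Z_{\Phi^\sharp}(\s^\sharp;\Psi)}{\prod_{\alpha\in\Phi^+}\zeta_S(2s_\alpha)} .
\]
\end{thm}

\begin{proof}
By strong approximation for $U$, the number $r_m(c)$ is the product over $p\notin S$ of the local densities $r_\phi(t(c))$, where $\phi$ is the characteristic function of $X(\cO_p)$. Write $t(c)=\prod_pp^{\beta_p}$. At $p$ we apply Theorem \ref{thm:local} with $z_i=|p|^{1/2-s_i}$ and $\eta=\prod_{p'\ne p}p'^{\,\beta_{p'}}$. Then
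\[
\z^{\bar\nu}=|p|^{1/2-s_{\bar\nu}},\qquad v^2\z^{2\alpha}=|p|^{-2s_\alpha},\qquad\omega_i=\leg{-m_i}{p}\prod_{p'\ne p}\leg{p'}{p}^{\langle\beta_{p'},\alpha_i^\vee\rangle}.
\]

The left side of the theorem thus becomes a sum over the choices, for each $p$, of a monomial $\z^{2\gamma_p}$ of $D_\Phi$ and an element $\lambda_p\in\Lambda_+^\sharp$. Almost all the choices are trivial, and $\beta_p=2\gamma_p+\bar\lambda_p$. Neither $\psi(c)$ nor any $\omega_i$ depends on the $\gamma_p$. The sum over the $\gamma_p$ therefore splits off, and it equals $\prod_{\alpha>0}\zeta_S(2s_\alpha)^{-1}$.

The families $(\lambda_p)$ correspond to the tuples $d$ through $\lambda_p=\sum_\nu\ord_p(d_\nu)\nu$, and $\psi(c)=\psi(\bar d)$. By the definition of $b$, the sign at $p$ is
\[
\sgn_\eta(\lambda_p)=\prod_i\leg{-m_i}{p}^{\ord_p d_{\nu_i'}}\cdot\leg{-1}{p}^{Q(\lambda_p)}\prod_{p'\ne p}\leg{p'}{p}^{b(\lambda_p,\lambda_{p'})}.
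\]
The first factor is $\prod_i(-m_i,d_{\nu_i'})_p$. In the last factor substitute $b=b_0+\kappa$. The symbols coming from $b_0$ are those of \eqref{eqn:H}. Together with the terms $f_{\lambda_p}\z^{\bar\lambda_p}$, taken over all $p$, they give $H(d)\prod_\nu|d_\nu|^{-s_{\bar\nu}}$.

For what remains we use the formula $(p^ka,p^{k'}a')_p=\epsilon^{kk'}\chi(a)^{k'}\chi(a')^k$, valid for units $a,a'$. It gives
\[
\leg{-1}{p}^{Q(\lambda_p)}\prod_{p'\ne p}\leg{p'}{p}^{\kappa(\lambda_p,\lambda_{p'})}=\prod_{\{\nu,\mu\}}(d_\nu,d_\mu)_p^{\kappa(\nu,\mu)}.
\]
By Hilbert reciprocity, the product over $p\notin S$ of these symbols and of the symbols $(-m_i,d_{\nu_i'})_p$ is $\Psi_m(d)$.
\end{proof}

Expanding $\Psi$ in characters writes $Z_{\Phi^\sharp}$ as a finite linear combination of products $Z_{\Phi_1}Z_{\Phi_2}$. For the first row of \eqref{eqn:table} there is a converse.

\begin{cor}
\label{cor:span}
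Let $\Phi$ be simply laced or of type $G_2$. As $m$ and $\psi$ vary, the series on the left side of Theorem \ref{thm:global} span the same complex vector space as the functions
\[
\frac{Z_\Phi(\s;\Psi')\,Z_\Phi(\s;\Psi'')}{\prod_{\alpha>0}\zeta_S(2s_\alpha)},
\]
where $\Psi'$ and $\Psi''$ range over all functions on $V^r$.
\end{cor}

\begin{proof}
Here $\Phi^\sharp=\Phi\times\Phi$, $\s^\sharp=(\s,\s)$, and $\bar d_i=d_{\nu_i}d_{\nu_i'}$. Every character of $V$ has the form $(-m_i,\cdot)_S$. Hence, as $m$ and the character $\psi$ vary, $\psi(\bar d)\prod_i(-m_i,d_{\nu_i'})_S$ runs through all characters of $V^{2r}$. The second product in \eqref{eqn:Psi} is a fixed function with values $\pm1$. The functions $\Psi$ of Theorem \ref{thm:global} therefore span all functions on $V^{2r}$.
\end{proof}

\section{Periods of Eisenstein series}
\label{sec:periods}

We now take $K=\Q$ and assume that the $m_i$ are positive rational numbers. The stabilizer of $1\in X$ in $G(\R)$ is then a maximal compact subgroup. By the Iwasawa decomposition, the symmetric space of $G(\R)$ is
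\[
X^+=\{g^*g:g\in G(\R)\}=\{x\in X(\R):\Delta_i(x)>0\text{ for all }i\}.
\]
Let $\Gamma$ be a subgroup of finite index in $G(\Z)$ that contains $B(\Z)$. Its Borel Eisenstein series is
\[
E_\Gamma(x,\s)=\sum_{\gamma\in\Gamma/B(\Z)}\ \prod_{i=1}^r\Delta_i(x\cdot\gamma)^{-s_i},\qquad x\in X^+,
\]
which converges absolutely for $\operatorname{Re}s_i>1$. For a $\Gamma$-stable set $\cX\subset X(\Q)\cap X^+$ with bounded denominators, put
\[
P_\Gamma(\cX,\s)=\sum_{x\in\cX/\Gamma}\frac{E_\Gamma(x,\s)}{\#\Gamma_x},
\]
where $\Gamma_x$ is the stabilizer of $x$, a finite group. Such weighted sums are the classical form of the period of $E_\Gamma$ over the stabilizer of a rational point of $X^+$.

The sum is finite. Indeed, by reduction theory each $G(\Z)$-orbit in $X^+$ contains a point $t\cdot u$ with $u$ in a fixed compact set and all $\alpha_i^\vee(t)$ bounded above. On the orbits that meet $\cX$, the numbers $\varpi_i(t)=\Delta_i(t\cdot u)$ are bounded away from $0$. Each $\varpi_i$ is a positive combination of the $\alpha_j^\vee$, so these points lie in a compact set. They also have bounded denominators, so they are finite in number.

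The group $U(\Z)$ has index $2^r$ in $B(\Z)$ and acts freely on $X^+$. Unfolding the Eisenstein series therefore gives
\begin{equation}
\label{eqn:unfold}
P_\Gamma(\cX,\s)=2^{-r}\sum_{x\in\cX/U(\Z)}\ \prod_{i=1}^r\Delta_i(x)^{-s_i}.
\end{equation}

Our first formula has no undetermined factors. Let $\Gamma_0(2)$ be the inverse image of $B(\Z/2)$ in $G(\Z)$.

\begin{thm}
\label{thm:exact}
Let all $m_i=1$ and let $S=\{2,\infty\}$. Let $\cX$ be the set of symmetric elements of $G(\Z)$ whose principal minors are positive and odd. Then
\[
P_{\Gamma_0(2)}(\cX,\s)=\frac{2^{-r}\,Z_{\Phi^\sharp}(\s^\sharp;\Psi)}{\prod_{\alpha>0}\zeta_S(2s_\alpha)},
\]
where
\[
\Psi(d)=\prod_{i=1}^r(-1)^{(d_{\nu_i'}-1)/2}\prod_{\{\nu,\mu\}}(-1)^{\kappa(\nu,\mu)(d_\nu-1)(d_\mu-1)/4}.
\]
In particular, the numerator is a rational linear combination of products of a series of type $\Phi_1$ and a series of type $\Phi_2$, each twisted by characters modulo $4$.
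\end{thm}

\begin{proof}
The set $\cX$ is stable under $\Gamma_0(2)$, since $B$ preserves the big cell modulo $2$. If the $c_i$ are odd, then $t(c)\cdot u\in G(\Z_2)$ exactly when $u\in U(\Z_2)$. By strong approximation, the number of $U(\Z)$-orbits in $\cX$ with minors $c$ is therefore $r_m(c)$. Now combine \eqref{eqn:unfold} with Theorem \ref{thm:global} for $\psi=1$. The stated $\Psi$ is \eqref{eqn:Psi} with the Hilbert symbols written out.
\end{proof}

Finally we allow any positive $m$ and any point $x_0\in X(\Q)\cap X^+$. The \emph{genus} of $x_0$ is the set of $x\in X(\Q)\cap X^+$ that lie in $x_0\cdot G(\Z_p)$ for every prime $p$.

\begin{thm}
\label{thm:genus}
Let $\cX$ be the genus of $x_0$. Let $S$ be a finite set of places containing $2$, $\infty$, and all primes $p$ for which $x_0\notin G(\Z_p)$ or some $m_i\notin\Z_p^\times$. Write $\s^\sharp=(\s^{(1)},\s^{(2)})$ according to the decomposition $\Phi^\sharp=\Phi_1\times\Phi_2$ of \eqref{eqn:table}. Then
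\[
P_{G(\Z)}(\cX,\s)=\frac1{\prod_{\alpha>0}\zeta_S(2s_\alpha)}\sum_{\Psi',\Psi''}C_{\Psi',\Psi''}(\s)\,Z_{\Phi_1}(\s^{(1)};\Psi')\,Z_{\Phi_2}(\s^{(2)};\Psi''),
\]
where $\Psi'$ and $\Psi''$ run through the finitely many tuples of real Dirichlet characters unramified outside $S$, and each $C_{\Psi',\Psi''}$ is a rational function of the $p^{-s_i}$, $p\in S$.
\end{thm}

\begin{proof}
Let $r_p(t)$ be the number of $u\in U(\Q_p)/U(\Z_p)$ with $t\cdot u\in x_0\cdot G(\Z_p)$. It depends only on $t$ modulo the squares in $T(\Z_p)$. By \eqref{eqn:unfold} and strong approximation,
\[
2^rP_{G(\Z)}(\cX,\s)=\sum_a\sum_{c\in\cM^r}\ \prod_pr_p(t(ac))\prod_i(a_ic_i)^{-s_i},
\]
where $a$ runs through the $r$-tuples of positive $S$-units.

For $p\notin S$ we use Theorem \ref{thm:local} and the remark after its proof. The factor $t(a)$ enters only through the signs $\omega_i$, so
\[
\prod_{p\notin S}r_p(t(ac))=r_{m'}(c),\qquad m_i'=m_i\,\alpha_i^\vee(t(a)).
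\]
This depends on $a$ only modulo squares. The product over the primes in $S$ depends on $c$ only through its class in $V^r$.

Fix the class of $a$ modulo squares and the class of $c$ in $V^r$. There are finitely many choices, and for each of them the double sum factors. The sum over $c$ is given by Theorem \ref{thm:global}, with $\psi$ the characteristic function of the chosen class. Expanding the resulting $\Psi$ in characters produces the products $Z_{\Phi_1}Z_{\Phi_2}$. The sum over $a$ is a product, over the primes $p\in S$, of series
\begin{equation}
\label{eqn:bad}
\sum_{\beta\equiv\beta_0\ (\mathrm{mod}\ 2\Lambda)}r_p(p^\beta\eta)\,p^{-\sum k_is_i},\qquad \beta=\sum k_i\alpha_i,
\end{equation}
with fixed $\beta_0\in\Lambda$ and $\eta\in T(\Z_p)$.

It remains to see that \eqref{eqn:bad} is rational. It is a constant multiple of the integral of $\prod|c_i|_p^{s_i-1}$ over the set of $(c,u)\in(\Q_p^\times)^r\times U(\Q_p)$ such that the $c_i$ lie in prescribed square classes and $t(c)\cdot u\in x_0\cdot G(\Z_p)$. This set is semialgebraic. On it the valuations of the $c_i$ are bounded below, and the part on which they take given values is compact. By a theorem of Denef \cite[Section 1]{Den}, the generating series of the volumes of a definable family of bounded $p$-adic sets, indexed by $\Z_{\geq0}^r$, is a rational function. Hence \eqref{eqn:bad} is rational in $p^{-s_1},\dots,p^{-s_r}$.
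\end{proof}

\begin{rem*}
For $G=Spin_{2r+1}$ the factor $Z_{\Phi_2}$ is a product of $r$ Dirichlet $L$-functions. The period is then linear in the series of type $A_{2r-1}$, evaluated at $(s_r,\dots,s_1,\dots,s_r)$. For $G=F_4$ the series of type $D_4$ is evaluated with $s_1$ at the central vertex and with $s_2$, $s_2+2s_3-1$, and $s_2+2s_3+2s_4-2$ at the outer vertices. These four variables are independent, so the full generating series of the shifted cubic moment of quadratic $L$-functions appears in the period.
\end{rem*}

\end{document}
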